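\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=\textup{(\roman*)},nosep}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Loj}{\L{}ojasiewicz}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}

\title{Neeman's inequality for hyperk\"ahler moment maps\\ via composition and symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
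\maketitle

\begin{abstract}
We prove that the norm-square of the hyperk\"ahler moment map of a linear action of any compact group satisfies the \Loj{} inequality with the optimal exponent $3/4$ on the whole space. This was known for tori. The proof passes repeatedly to normal spaces of orbits until Euler's identity applies. The same argument shows that the optimal exponent is $1/2$ or $3/4$ at every zero of a hyperk\"ahler moment map, at every instanton on a K3 surface or a flat four-torus, and at every solution of Hitchin's equations.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a compact Lie group $K$ act unitarily on $\C^n$ with quadratic moment map $\mu$, and set $f:=|\mu|^2/2$. Neeman's inequality states that, for some $c>0$,
\begin{equation}\label{eq:neeman}
\forall x\in\C^n,\qquad |\nabla f(x)|\geq c\,f(x)^{3/4}.
\end{equation}
It improves on the gradient inequality of \Loj{} \cite{loj} in two ways. It is global even though $f$ need not be proper, and its exponent is the smallest that a nonzero quartic form can have. Neeman \cite{neeman} proved it for tori and conjectured it in general, and Fisher \cite[Theorem 4.7]{fisher} proved the conjecture. A local version for compact manifolds appears in work of Woodward \cite[Appendix A]{woodward}. The inequality has three standard consequences (see Section~\ref{sec:grad}):
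\begin{enumerate}
\item gradient trajectories have finite length and converge at the rate $O(t^{-1/2})$;
\item the error bound $d(x,\mu^{-1}(0))\leq C|\mu(x)|^{1/2}$ holds everywhere;
\item the gradient flow retracts the space onto $\mu^{-1}(0)$, uniformly in the initial point.
\end{enumerate}

Many moduli spaces are cut out by three moment maps instead of one \cite{hklr}. Here $K$ acts linearly on $\Hq^n$, and the hyperk\"ahler moment map $\mu=(\mu_1,\mu_2,\mu_3)$ takes values in $\fk^3$. The ADHM equations are a basic example, in which $f$ is a multiple of
$$\big\|[B_1,B_1^*]+[B_2,B_2^*]+ii^*-j^*j\big\|_F^2+4\big\|[B_1,B_2]+ij\big\|_F^2 .$$
Quiver varieties \cite{nakajima} provide many more. Morse theory in this setting requires control of the gradient flow at infinity \cite{jkk}. With this in mind, Fisher \cite{fisher,thesis} extended \eqref{eq:neeman} to hyperk\"ahler moment maps of tori, and left the nonabelian case open.

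The obstacle is algebraic. A single element $\mu(x)\in\fk$ can be conjugated into a maximal torus, and this reduces \eqref{eq:neeman} to the abelian case. A triple cannot be conjugated in this way. Its failure to commute appears in the identity
$$|\nabla f(x)|^2=\sum_{i=1}^3|\mu_i(x)\,x|^2+6\big\langle\mu_3(x),[\mu_1(x),\mu_2(x)]\big\rangle .$$
The last term has no sign. It is of order $f^{3/2}$, which is exactly the order of the lower bound one is trying to prove.

The same difficulty arises in gauge theory. \Loj--Simon inequalities \cite{simon} are available for the Yang--Mills energy \cite{rade,feehan-flat} and for Higgs bundles \cite{wilkin}, in general with an unspecified exponent. Feehan \cite{feehan-mb} obtained the exponent $1/2$ in Morse--Bott situations. Amdeberhan and H\`a \cite{ah} recently deduced from Fisher's theorem that the optimal exponent at the product connection on $T^2$ is $3/4$ for nonabelian structure groups. Reducible instantons and Higgs bundles call for a hyperk\"ahler version of that theorem.

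Our approach comes from the calculus of Josz and Ouyang \cite{jo}, who compute Kurdyka--\Loj{} exponents by two reductions. Their composition rule removes the directions in which an inner map has constant rank. Their symmetry rule removes the directions along an orbit, so that the inequality need only be checked on a normal space. One application of these rules is not enough here, because the zero set of $\mu$ is again singular in the normal space. We therefore iterate the passage to the normal space, and stop at the length scale $\rho:=|\mu(x)|^{1/2}$. This produces a subgroup $H$ and a point $z$ fixed by $H$ with $|x-z|=O(\rho)$. If the gradient is small, then the identity above forces the components of $\mu(x)$ to lie close to the Lie algebra of $H$. Euler's identity centered at $z$ then gives $\langle\nabla f(x),x-z\rangle\approx2\rho^4$, and hence $|\nabla f(x)|\gtrsim\rho^3$.

The outcome is that \eqref{eq:neeman} holds for the hyperk\"ahler moment map of every linear action of a compact group (Theorem~\ref{thm:linear}). Table~\ref{tab} lists this result together with its local and infinite-dimensional counterparts.

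\begin{table}[ht]
\centering
\caption{Exponent of $f=|\mu|^2/2$ at its zeros.}\label{tab}
\small
\begin{tabular}{|l|l|l|}
\hline
Setting & Earlier work & This paper\\ \hline
linear hyperk\"ahler action & $3/4$ for tori \cite{fisher} & $3/4$, globally (Theorem~\ref{thm:linear})\\
commuting $n$-tuples & $3/4$ for $n=2$ \cite{fisher,ah} & $3/4$, globally (Theorem~\ref{thm:commuting})\\
hyperk\"ahler manifold & unspecified \cite{loj} & $1/2$ or $3/4$ (Theorem~\ref{thm:manifold})\\
instantons on K3 or $T^4$ & $1/2$ if Morse--Bott \cite{feehan-mb} & $1/2$ or $3/4$ (Theorem~\ref{thm:gauge})\\
Hitchin's equations & unspecified & $1/2$ or $3/4$ (Theorem~\ref{thm:gauge})\\ \hline
\end{tabular}
\end{table}

We also treat the shifted functions $|\mu-\alpha|^2/2$, where $\alpha$ is central, with a constant independent of $\alpha$. For $\alpha\neq0$ these functions have critical points of positive energy, and our inequality holds only outside an intermediate band of energies. We prove nothing inside that band. In particular, we do not claim that every trajectory of a shifted function is bounded. Our constants come from compactness arguments and are not explicit. Finally, all three moment maps are needed: the inequality fails for the complex moment map $\mu_2+\sqrt{-1}\,\mu_3$ alone (Example~\ref{ex}).

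Section~\ref{sec:background} fixes notation and recalls standard facts. Section~\ref{sec:rules} proves the composition and symmetry rules, and Section~\ref{sec:applications} applies them. The counterexample is in the Appendix.

\section{Background}\label{sec:background}

All Hilbert spaces are real, and $|\cdot|$ denotes their norms. The letter $C$ stands for a positive constant that may change from line to line.

\subsection{Gradient inequalities}\label{sec:grad}

A smooth function $f\geq0$ has \emph{exponent} $\theta$ at a zero $\overline x$ if $|\nabla f|\geq cf^\theta$ near $\overline x$ for some $c>0$. For $f=|\mu|^2/2$, the exponent $3/4$ amounts to $|\nabla f|\geq c|\mu|^{3/2}$, and the exponent $1/2$ amounts to $|\nabla f|\geq c|\mu|$. The next fact is the classical argument of \Loj.

\begin{fact}\label{fact:flow}
Let $x'=-\nabla f(x)$ on $[0,T)$, where $f=|\mu|^2/2$, and set $r(t):=|\mu(x(t))|$. If $|\nabla f|\geq c|\mu|^{3/2}$ along the trajectory, then
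$$\forall t\in(0,T),\qquad r(t)\leq\frac1{c^2t}\qquad\text{and}\qquad\int_t^T|x'|\leq\frac2c\,r(t)^{1/2}.$$
\end{fact}
\begin{proof}
As long as $r>0$, we have $rr'=-|\nabla f|^2$. Hence $r'\leq-c^2r^2$ and $-(r^{1/2})'\geq c|x'|/2$, and it remains to integrate. If $r$ vanishes, the trajectory is constant from then on.
\end{proof}

\subsection{Compact group actions}

Let $K$ be a compact Lie group, whose Lie algebra $\fk$ carries an invariant inner product. Actions of $K$ on Hilbert spaces are linear, orthogonal, and continuous. The stabilizer of $x$ is $K_x$, and its Lie algebra $\fk_x$ is called an \emph{isotropy algebra}. Given a closed subgroup $H$ with Lie algebra $\fh$, the space of $H$-fixed vectors in $\cX$ is $\cX^H$. The orthogonal projection onto $\cX^H$ is $P_H:=\int_Hh\,dh$, so it commutes with continuous $H$-equivariant linear maps. For $\xi\in\fk^m$, we write $\xi^{\fh}$ for the orthogonal projection of $\xi$ onto $\fh^m$.

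We use two classical results \cite{bredon}. A finite-dimensional representation of $K$ has finitely many conjugacy classes of stabilizers. For an isometric action on a Riemannian manifold, every point near $\overline x$ can be moved by the group to $\exp_{\overline x}(w)$, where $w$ is small and normal to the orbit of $\overline x$ (the slice theorem).

\subsection{Moment maps}

Let $M$ be a hyperk\"ahler manifold, with complex structures satisfying $I_1I_2=I_3$. Let a group $G$ act on $M$ preserving this structure, with infinitesimal action $L_x:\fg\to T_xM$. A \emph{hyperk\"ahler moment map} is an equivariant map $\mu:M\to\fg^3$ such that
\begin{equation}\label{eq:moment}
\forall\eta\in\fg,\ \forall w\in T_xM,\qquad\langle d(\mu_i)_xw,\eta\rangle=\langle I_iL_x\eta,w\rangle .
\end{equation}
If $\alpha\in\fg^3$ is fixed by $G$, in which case we call it \emph{central}, then $\mu-\alpha$ is also a moment map. A linear action on $\Hq^n$ has the \emph{quadratic} moment map $\langle\mu_i(x),\eta\rangle:=\langle I_i\eta x,x\rangle/2$.

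Equivariance gives $d(\mu_i)_xL_x\eta'=[\eta',\mu_i(x)]$. Together with \eqref{eq:moment}, this yields
\begin{equation}\label{eq:bracket}
\langle I_iL_x\eta,L_x\eta'\rangle=\langle\mu_i(x),[\eta,\eta']\rangle .
\end{equation}
The following identity is well known. It underlies the abelian case in \cite{fisher}, and it is the analogue of the Bochner formula for Yang--Mills fields \cite{bl}.

\begin{fact}\label{fact:bochner}
With $f:=|\mu|^2/2$ and $\xi:=\mu(x)$, we have
$$\nabla f(x)=\sum_iI_iL_x\xi_i\qquad\text{and}\qquad|\nabla f(x)|^2=\sum_i|L_x\xi_i|^2+6\langle\xi_3,[\xi_1,\xi_2]\rangle .$$
\end{fact}
\begin{proof}
The first formula is \eqref{eq:moment}. By \eqref{eq:bracket},
$$\langle I_1L_x\xi_1,I_2L_x\xi_2\rangle=\langle I_3L_x\xi_1,L_x\xi_2\rangle=\langle\xi_3,[\xi_1,\xi_2]\rangle .$$
The right-hand side is unchanged by cyclic permutations, so the other two cross terms are equal to it.
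\end{proof}

\section{Calculus rules}\label{sec:rules}

The rules of this section concern equivariant maps and do not involve complex structures.

\subsection{Composition rule}

Let $K$ act on Hilbert spaces $\cX$ and $\cE$, and let $B\subseteq\cX$ be an open ball centered at the origin. Let $\mu:B\to\cE$ be an equivariant $C^3$ map whose second and third derivatives are bounded by $C_2$ and $C_3$. Set $f:=|\mu|^2/2$. We make two assumptions.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=3em]
\item\label{A1} $\mu(0)=0$, the space $V:=\Ker d\mu_0$ is finite-dimensional, and $\im d\mu_0$ is closed.
\item\label{A2} $(\im d\mu_0)^\perp=\fk^m$ as orthogonal representations, and $\langle\zeta,d\mu_z(\cdot)\rangle=0$ for all $z\in B$ and $\zeta\in(\fk_z)^m$.
\end{enumerate}
Fix a continuous equivariant projection $\pi:\cX\to V$. Let $\kappa(x)=(\kappa_1(x),\dots,\kappa_m(x))$ be the orthogonal projection of $\mu(x)$ onto $\fk^m$. The first lemma disposes of the directions in which $d\mu_0$ is invertible, leaving only the finite-dimensional data $\pi x$ and $\kappa(x)$.

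\begin{lemma}\label{lem:reduce}
Assume \ref{A1} and \ref{A2}. There exist $C,r>0$ such that, for all $|x|<r$ and all closed subgroups $H$ of $K$,
\begin{enumerate}
\item $|\mu(x)-\kappa(x)|\leq C\big(|df_x|+|x|\,|\mu(x)|\big)$;
\item $|x-P_Hx|\leq C\big(|\mu(x)|+d(\pi x,V^H)\big)$;
\item $\langle\zeta,\mu(P_Hx)\rangle=0$ for all $\zeta\in\fh^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z:=P_Hx$ and $b:=x-z$.

(i) Since the range of $d\mu_0$ is closed, $|\mu(x)-\kappa(x)|\leq C|d\mu_0^*\mu(x)|$. Now use $|df_x|=|d\mu_x^*\mu(x)|$ and $\|d\mu_x-d\mu_0\|\leq C_2|x|$.

(ii) We have $\mu(x)=\mu(z)+d\mu_0b+R$ with $|R|\leq C_2|x||b|$. The vector $\mu(z)$ is fixed by $H$, while $P_Hd\mu_0b=d\mu_0P_Hb=0$. Thus $d\mu_0b=(1-P_H)(\mu(x)-R)$. Moreover $|\pi b|=|(1-P_H)\pi x|=d(\pi x,V^H)$. By \ref{A1} and the open mapping theorem,
$$|b|\leq C\big(|d\mu_0b|+|\pi b|\big)\leq C\big(|\mu(x)|+C_2|x||b|+d(\pi x,V^H)\big).$$
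The middle term is absorbed when $r$ is small.

(iii) By \ref{A2}, the function $s\mapsto\langle\zeta,\mu(sz)\rangle$ is constant on $[0,1]$. It vanishes at $s=0$.
\end{proof}

This already settles the case where the identity component of $K$ fixes the kernel.

\begin{theorem}\label{thm:composition}
Assume \ref{A1} and \ref{A2}. If $\fk$ acts trivially on $V$, then there exists $c>0$ such that $|df_x|\geq c|\mu(x)|$ near the origin.
\end{theorem}
\begin{proof}
Let $H$ be the identity component of $K$, so that $V^H=V$. Lemma~\ref{lem:reduce}(ii) gives $|x-P_Hx|\leq C|\mu(x)|$. For $\zeta\in\fk^m$, the function $\langle\zeta,\mu\rangle$ and its derivative vanish at $P_Hx$, by Lemma~\ref{lem:reduce}(iii) and \ref{A2}. Taylor's formula therefore gives $|\kappa(x)|\leq C|\mu(x)|^2$. By Lemma~\ref{lem:reduce}(i),
$$|\mu(x)|\leq C\big(|\mu(x)|^2+|df_x|+|x||\mu(x)|\big).$$
The first and last terms on the right are absorbed near the origin.
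\end{proof}

\subsection{Symmetry rule}

The general case needs two more ingredients. The first selects a subgroup adapted to a sequence of points that may be unbounded. Its proof descends through the normal spaces of orbits, a device familiar from equivariant desingularization \cite{kirwan}.

\begin{lemma}\label{lem:slices}
Let $K$ act on a finite-dimensional space $V$, and let $(v_k)$ be a sequence in $V$. After passing to a subsequence and moving each $v_k$ within its orbit, there is a closed subgroup $H$ of $K$ such that
\begin{enumerate}
\item $d(v_k,V^H)$ is bounded;
\item there are $\epsilon_k\to0$ such that $|\eta|\leq\epsilon_k|\eta v_k|$ for all $\eta\in\fh^\perp$;
\item if $\eta_k\in\fk$ and $\eta_kv_k$ are both bounded, then $d(\eta_k,\fh)\to0$;
\item $\fh$ is an isotropy algebra of $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Step 1: Reduce to (i) and (ii).} Suppose that (i) and (ii) hold, and let $z_k:=P_Hv_k$. For $\eta_k$ as in (iii), write $\eta_k=\zeta_k+\eta_k^\perp$ with $\zeta_k\in\fh$ and $\eta_k^\perp\in\fh^\perp$. The sequence $\zeta_kv_k=\zeta_k(v_k-z_k)$ is bounded by (i). Hence so is $\eta_k^\perp v_k$, and $\eta_k^\perp\to0$ by (ii). Next, (i) and (ii) give $|\eta|\leq\epsilon_k(|\eta z_k|+C|\eta|)$ for $\eta\in\fh^\perp$. Thus $\fk_{z_k}=\fh$ for large $k$, which is (iv).

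\textit{Step 2: Pass to a normal space.} We prove (i) and (ii) by induction on $K$, ordered first by dimension and then by number of components. The component of $v_k$ in $V^K$ affects neither statement, so we may assume that $V^K=\{0\}$. If $(v_k)$ has a bounded subsequence, take $H:=K$.

Otherwise, we may assume that $|v_k|\to\infty$ and that $v_k/|v_k|$ converges to a unit vector $u$. Then $K_u\neq K$. Move $v_k$ to a point of its orbit that maximizes $\langle\cdot,u\rangle$. We still have $v_k/|v_k|\to u$. The first-order optimality condition says that $v_k$ lies in the normal space $N:=(\fk u)^\perp$.

Apply the induction hypothesis to the action of $K_u$ on $N$. Moving the $v_k$ by $K_u$ preserves both $v_k\in N$ and $v_k/|v_k|\to u$. We obtain $H\subseteq K_u$ satisfying (i), and $\epsilon_k'\to0$ such that $|\eta'|\leq\epsilon_k'|\eta'v_k|$ for all $\eta'\in\fk_u\cap\fh^\perp$.

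\textit{Step 3: Restore the directions along the orbit.} Let $\eta\in\fh^\perp$. Write $\eta=\eta'+\eta''$ with $\eta'\in\fk_u\cap\fh^\perp$ and $\eta''\in\fk_u^\perp$. Let $\Pi$ be the orthogonal projection onto $\fk u$. Since $\eta'v_k\in N$, we have $\Pi\eta v_k=\Pi\eta''v_k$. The linear map $\eta''\mapsto\Pi\eta''u=\eta''u$ is injective on $\fk_u^\perp$, and $v_k/|v_k|\to u$. Hence, for large $k$ and uniformly in $\eta$,
$$|\eta''|\,|v_k|\leq C|\Pi\eta''v_k|\leq C|\eta v_k| .$$
It follows that $|\eta'v_k|\leq|\eta v_k|+|\eta''v_k|\leq C|\eta v_k|$. Therefore $|\eta|\leq C(\epsilon_k'+|v_k|^{-1})|\eta v_k|$, which proves (ii).
\end{proof}

The second ingredient is an approximate Euler identity centered at a fixed point of $H$.

\begin{lemma}\label{lem:euler}
Let a compact group $H$ act on $\cX$ and $\cE$. Let $\mu$ be an equivariant $C^3$ map from $\cX$, or from an open ball centered at its origin, to $\cE$. Suppose that the second and third derivatives of $\mu$ are bounded by $C_2$ and $C_3$, and set $f:=|\mu|^2/2$. Given $x$, let $z:=P_Hx$, $b:=x-z$, and $\xi:=\mu(x)$. If $\zeta\in\cE$ satisfies $\langle\zeta,d\mu_z(\cdot)\rangle=0$, then
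$$\Big|df_x(b)-2|\xi|^2+2\langle\zeta,\mu(z)\rangle\Big|\leq3|\xi-\zeta|\big(|\xi|+C_2|b|^2\big)+C_3|\zeta||b|^3 .$$
\end{lemma}
\begin{proof}
Write $\xi=\mu(z)+d\mu_zb+R$ with $|R|\leq C_2|b|^2/2$. As $z$ is fixed by $H$, so is $\mu(z)$, and $d\mu_z$ is equivariant. Hence $d\mu_zb=(1-P_H)(\xi-R)$. Since $|d\mu_xb-d\mu_zb|\leq C_2|b|^2$, we obtain
\begin{equation}\label{eq:dmub}
|d\mu_xb-2\xi|\leq3|\xi|+\tfrac32C_2|b|^2 .
\end{equation}
Next, the function $q(s):=\langle\zeta,\mu(z+sb)\rangle$ satisfies $q'(0)=0$. Integration by parts gives
$$q'(1)-2q(1)+2q(0)=\int_0^1s(1-s)\,q'''(s)\,ds,$$
and so
\begin{equation}\label{eq:zeta}
\big|\langle\zeta,d\mu_xb-2\xi\rangle+2\langle\zeta,\mu(z)\rangle\big|\leq C_3|\zeta||b|^3 .
\end{equation}
Finally, $df_x(b)-2|\xi|^2=\langle\xi-\zeta,d\mu_xb-2\xi\rangle+\langle\zeta,d\mu_xb-2\xi\rangle$. Apply \eqref{eq:dmub} to the first term and \eqref{eq:zeta} to the second.
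\end{proof}

We give the symmetry rule in a global form and in a local form. For the global form, let $K$ act on a finite-dimensional space $V$, and let $\mu:V\to\fk^m$ be an equivariant homogeneous quadratic map such that
\begin{equation}\label{eq:vanish}
\forall z\in V,\ \forall\zeta\in(\fk_z)^m,\qquad\langle\zeta,d\mu_z(\cdot)\rangle=0 .
\end{equation}
Since $\mu$ is quadratic, this implies
\begin{equation}\label{eq:shift}
\forall z\in V^H,\ \forall b\in V,\qquad\mu(z+b)^{\fh}=\mu(b)^{\fh}.
\end{equation}
For central $\alpha\in\fk^m$, define $f_\alpha:=|\mu-\alpha|^2/2$ and
$$\gamma(\alpha):=\min\big\{|\alpha^{\fh}|:\ \fh\text{ is an isotropy algebra of }V\text{ and }\alpha^{\fh}\neq0\big\},$$
with $\gamma(0):=\infty$. The number $|\alpha^{\fh}|$ depends only on the conjugacy class of $\fh$. The minimum is therefore taken over a finite set, and $\gamma(\alpha)>0$.

\begin{theorem}\label{thm:global}
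Assume \eqref{eq:vanish}. For every $\Lambda>0$ there exists $c>0$ with the following property. Let $x\in V$, let $\alpha$ be central, and set $\xi:=\mu(x)-\alpha$. Suppose that $\max_i|\xi_ix|\leq\Lambda|\xi|^{3/2}$, and that $|\xi|\leq c\gamma(\alpha)$ or $|\xi|\geq2|\alpha|$. Then $|\nabla f_\alpha(x)|\geq c|\xi|^{3/2}$.
\end{theorem}
\begin{proof}
Suppose that the statement fails for $c=1/k$ at $(x_k,\alpha_k)$, and let $\xi_k:=\mu(x_k)-\alpha_k$. All the conditions are invariant under $K$ and under the scaling $(x,\alpha)\mapsto(sx,s^2\alpha)$. We may thus assume that $|\xi_k|=1$. Then $\nabla f_{\alpha_k}(x_k)\to0$, the vectors $\xi_{k,i}x_k$ are bounded, and for each $k$ either $\gamma(\alpha_k)\geq k$ or $|\alpha_k|\leq1/2$.

Apply Lemma~\ref{lem:slices} to $(x_k)$. Set $z_k:=P_Hx_k$, $b_k:=x_k-z_k$, and $\zeta_k:=\xi_k^{\fh}$. The sequence $(b_k)$ is bounded, and $\xi_k-\zeta_k\to0$.

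By \eqref{eq:shift}, the sequence $\alpha_k^{\fh}=\mu(b_k)^{\fh}-\zeta_k$ is bounded. Since $\fh$ is an isotropy algebra, $\gamma(\alpha_k)\geq k$ forces $\alpha_k^{\fh}=0$ once $k$ is large. In both cases, then, $|\alpha_k^{\fh}|\leq1/2$ for large $k$.

Now apply Lemma~\ref{lem:euler} to the map $\mu-\alpha_k$, for which $C_3=0$ and $C_2$ does not depend on $k$. Its hypothesis holds by \eqref{eq:vanish}, and $\langle\zeta_k,\mu(z_k)\rangle=0$ by \eqref{eq:shift}. We get
$$\langle\nabla f_{\alpha_k}(x_k),b_k\rangle=2+2\langle\zeta_k,\alpha_k^{\fh}\rangle+o(1)\geq1+o(1).$$
The left-hand side tends to zero, a contradiction.
\end{proof}

For the local form, we return to the setting of the composition rule.

\begin{theorem}\label{thm:local}
Assume \ref{A1} and \ref{A2}. For every $\Lambda>0$ there exist $c,r>0$ such that, for all $|x|<r$,
$$\max_i|\kappa_i(x)\,\pi x|\leq\Lambda|\mu(x)|^{3/2}\quad\Longrightarrow\quad|df_x|\geq c|\mu(x)|^{3/2}.$$
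\end{theorem}
\begin{proof}
Suppose not. Then there are points $x_k\to0$ that satisfy the hypothesis, with $\rho_k:=|\mu(x_k)|^{1/2}>0$ and $|df_{x_k}|=o(\rho_k^3)$. Note that $\rho_k\to0$. Lemma~\ref{lem:reduce}(i) gives $|\mu(x_k)-\kappa(x_k)|=o(\rho_k^2)$.

Apply Lemma~\ref{lem:slices} to $v_k:=\pi x_k/\rho_k$, and move $x_k$ by the same elements of $K$ as $v_k$. For each $i$, the elements $\eta_k:=\kappa_i(x_k)/\rho_k^2$ are bounded, and $|\eta_kv_k|\leq\Lambda$. By Lemma~\ref{lem:slices}(iii), $\zeta_k:=\kappa(x_k)^{\fh}$ satisfies
$$|\mu(x_k)-\zeta_k|=o(\rho_k^2).$$
Since $d(\pi x_k,V^H)=O(\rho_k)$, Lemma~\ref{lem:reduce}(ii) shows that $b_k:=x_k-P_Hx_k$ satisfies $|b_k|=O(\rho_k)$.

By \ref{A2}, Lemma~\ref{lem:euler} applies with $\zeta=\zeta_k$. The term $\langle\zeta_k,\mu(P_Hx_k)\rangle$ vanishes by Lemma~\ref{lem:reduce}(iii). Hence $df_{x_k}(b_k)=2\rho_k^4+o(\rho_k^4)$. This contradicts $|df_{x_k}|\,|b_k|=o(\rho_k^4)$.
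\end{proof}

\section{Applications}\label{sec:applications}

In each application, a Bochner identity supplies the hypothesis of the symmetry rule at the points where the gradient is small.

\subsection{Linear actions}

Let $K$ act linearly on $\Hq^n$ preserving the hyperk\"ahler structure, and let $\mu$ be the quadratic moment map. Call a central $\alpha\in\fk^3$ \emph{generic} if $\alpha^{\fh}\neq0$ for every nonzero isotropy algebra $\fh$. The following theorem is our main result.

\begin{theorem}\label{thm:linear}
There exists $c>0$, depending only on the action and the inner products, such that the following hold for all $x\in\Hq^n$ and all central $\alpha\in\fk^3$.
\begin{enumerate}
\item $|\nabla f_0(x)|\geq c|\mu(x)|^{3/2}$.
\item If $|\mu(x)-\alpha|\leq c\gamma(\alpha)$ or $|\mu(x)-\alpha|\geq2|\alpha|$, then $|\nabla f_\alpha(x)|\geq c|\mu(x)-\alpha|^{3/2}$.
\item If $\alpha\neq0$ is generic and $|\mu(x)-\alpha|\leq c\gamma(\alpha)$, then $|\nabla f_\alpha(x)|\geq c\gamma(\alpha)^{1/2}|\mu(x)-\alpha|$.
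\end{enumerate}
\end{theorem}
\begin{proof}
Item (i) is the case $\alpha=0$ of (ii). Condition \eqref{eq:vanish} follows from \eqref{eq:moment}. Set $\xi:=\mu(x)-\alpha$. Fact~\ref{fact:bochner}, applied to the moment map $\mu-\alpha$, provides a constant $C_0$ independent of $x$ and $\alpha$ such that
\begin{equation}\label{eq:linB}
\max_i|\xi_ix|\leq|\nabla f_\alpha(x)|+C_0|\xi|^{3/2}.
\end{equation}

(ii) If $|\nabla f_\alpha(x)|\geq|\xi|^{3/2}$, there is nothing to prove. Otherwise, \eqref{eq:linB} allows us to apply Theorem~\ref{thm:global} with $\Lambda:=1+C_0$.

(iii) Suppose that the claim fails for $c=1/k$ at $(x_k,\alpha_k)$. Rescale so that $\gamma(\alpha_k)=k$. Then $0<|\xi_k|\leq1$ and $|\nabla f_{\alpha_k}(x_k)|\leq|\xi_k|$. By \eqref{eq:linB}, the vectors $\xi_{k,i}x_k/|\xi_k|$ are bounded. Apply Lemma~\ref{lem:slices} to $(x_k)$. The unit vectors $\xi_k/|\xi_k|$ approach $\fh^3$, so $\fh$ is a nonzero isotropy algebra. Genericity then gives $|\alpha_k^{\fh}|\geq k$. However, $\alpha_k^{\fh}=\mu(x_k-P_Hx_k)^{\fh}-\xi_k^{\fh}$ is bounded, a contradiction.
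\end{proof}

The exponent in (i) is optimal as soon as $\mu\not\equiv0$, because $f_0$ and $\nabla f_0$ are homogeneous of degrees four and three. Some restriction on the energy is necessary in (ii), because the origin is a critical point with $|\mu-\alpha|=|\alpha|$.

\begin{corollary}\label{cor:flow}
Let $S:=\{x:|\mu(x)-\alpha|\leq c\gamma(\alpha)\}$, so that $S=\Hq^n$ when $\alpha=0$. Every gradient trajectory of $f_\alpha$ that starts in $S$ converges to a point $x_\infty\in\mu^{-1}(\alpha)$, and
$$|x(t)-x_\infty|\leq2c^{-2}t^{-1/2}.$$
The flow defines an equivariant strong deformation retraction of $S$ onto $\mu^{-1}(\alpha)$. Moreover,
$$\forall x\in S,\qquad d(x,\mu^{-1}(\alpha))\leq2c^{-1}|\mu(x)-\alpha|^{1/2}.$$
\end{corollary}
\begin{proof}
The set $S$ is invariant under the forward flow, so Fact~\ref{fact:flow} applies. Trajectories in $S$ have finite length, hence exist for all positive times and converge. Both estimates follow from the bounds in that fact. The convergence is uniform on $S$, so the flow extends continuously to $t=\infty$.
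\end{proof}

\subsection{Commuting tuples}

The global rule is not limited to moment maps. Let $K$ act on $\fk^n$ by simultaneous conjugation, and consider
$$f(X):=\frac12\sum_{i<j}\big|[X_i,X_j]\big|^2 .$$

\begin{theorem}\label{thm:commuting}
There exists $c>0$ such that $|\nabla f(X)|\geq cf(X)^{3/4}$ for all $X\in\fk^n$.
\end{theorem}
\begin{proof}
Let $F_{ij}:=[X_i,X_j]$ and $\mu(X):=(F_{ij})_{i<j}$. Condition \eqref{eq:vanish} holds because $\langle\zeta,[Z,W]\rangle=\langle[\zeta,Z],W\rangle$ vanishes when $\zeta$ commutes with $Z$.

The operators $D_k:=\ad X_k$ are skew-adjoint, and $[D_i,D_k]=\ad F_{ik}$. The $j$-th component of $\nabla f(X)$ is $-\sum_iD_iF_{ij}$. The Jacobi identity reads $D_kF_{ij}=D_iF_{kj}-D_jF_{ki}$. Hence
$$\sum_{i,j,k}|D_kF_{ij}|^2=2\sum_{i,j,k}\langle D_kF_{ij},D_iF_{kj}\rangle=2|\nabla f(X)|^2-2\sum_{i,j,k}\langle[F_{ik},F_{ij}],F_{kj}\rangle .$$
This gives $\max_{i<j}|F_{ij}\cdot X|\leq C(|\nabla f(X)|+|\mu(X)|^{3/2})$. Either $|\nabla f(X)|\geq|\mu(X)|^{3/2}$, or Theorem~\ref{thm:global} applies with $\alpha=0$ and $\Lambda:=2C$.
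\end{proof}

\subsection{Hyperk\"ahler manifolds}

Let a compact Lie group $G$ act on a hyperk\"ahler manifold $M$ with moment map $\mu$, and let $\overline x\in\mu^{-1}(0)$. Set
\begin{equation}\label{eq:KV}
L:=L_{\overline x},\qquad K:=G_{\overline x},\qquad V:=\Ker d\mu_{\overline x}\cap\Ker L^* .
\end{equation}
The representation $V$ of $K$ determines the optimal exponent.

\begin{theorem}\label{thm:manifold}
The function $f=|\mu|^2/2$ has exponent $3/4$ at $\overline x$. If $\fk$ acts trivially on $V$, then it has exponent $1/2$. Otherwise, it has no exponent smaller than $3/4$.
\end{theorem}
\begin{proof}
\textit{Step 1: Restrict to the normal space.} Let $\cX:=\Ker L^*$, $\cE:=\fg^3$, and $\widetilde\mu:=\mu\circ\exp_{\overline x}$ on a small ball in $\cX$. As in the symmetry rule of \cite{jo}, invariance and the slice theorem reduce the gradient inequalities to points $x=\exp_{\overline x}(w)$ with $w\in\cX$. At such points, the derivative of $|\widetilde\mu|^2/2$ has norm at most $C|\nabla f(x)|$.

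Since $\mu(\overline x)=0$, identity \eqref{eq:bracket} shows that the four spaces $\im L$, $I_1\im L$, $I_2\im L$, $I_3\im L$ are pairwise orthogonal. By \eqref{eq:moment}, $d\mu_{\overline x}$ therefore vanishes on $\im L$, and its adjoint $\xi\mapsto\sum_iI_iL\xi_i$ has kernel $\fk^3$. Also, $V$ is the orthogonal complement of the four spaces, so it is invariant under each $I_i$. Thus $\widetilde\mu$ satisfies \ref{A1} and the first half of \ref{A2}. The second half follows from \eqref{eq:moment}. Theorem~\ref{thm:composition} now gives the exponent $1/2$ when $\fk$ acts trivially on $V$.

\textit{Step 2: Apply the symmetry rule.} Let $\pi$ be the orthogonal projection onto $V$. Write $\xi:=\mu(x)$ and $\xi_i=\kappa_i+\theta_i$, with $\kappa_i\in\fk$ and $\theta_i\in\fk^\perp$. By equivariance of the exponential map,
$$L_x\xi_i=L_x\theta_i+d(\exp_{\overline x})_w(\k_i w),\qquad \k_i:=\kappa_i .$$
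The linear map $(\theta,w')\mapsto L_x\theta+d(\exp_{\overline x})_ww'$ is injective on $\fk^\perp\times\cX$ when $w=0$. It is therefore bounded below uniformly for small $w$. With Fact~\ref{fact:bochner}, we get
\begin{equation}\label{eq:localB}
|\kappa_i\,\pi w|\leq C|L_x\xi_i|\leq C\big(|\nabla f(x)|+|\xi|^{3/2}\big).
\end{equation}
Either $|\nabla f(x)|\geq|\xi|^{3/2}$, or Theorem~\ref{thm:local} applies with $\Lambda:=2C$. In both cases $|\nabla f(x)|\geq c|\xi|^{3/2}$.

\textit{Step 3: Show optimality.} Suppose that $\eta\in\fk$ acts nontrivially on $V$. Then $I_1\eta$ is a nonzero symmetric operator on $V$, so $\langle I_1\eta u,u\rangle\neq0$ for some $u\in V$. By \eqref{eq:moment}, this number is the Hessian of $\langle\eta,\mu_1\rangle$ at its critical point $\overline x$, evaluated at $u$. Hence the projection $\zeta$ of $d^2\widetilde\mu_0(u,u)/2$ onto $\fk^3$ is nonzero. Since $\im d\widetilde\mu_0=(\fk^3)^\perp$, there is $w\in\cX$ with $d\widetilde\mu_0w+d^2\widetilde\mu_0(u,u)/2=\zeta$.

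Along the curve $x(s):=\exp_{\overline x}(su+s^2w)$, we have $\mu(x(s))=s^2\zeta+O(s^3)$ and $L_{x(s)}\zeta_i=O(s)$. Thus $f(x(s))$ is of exact order $s^4$, while $\nabla f(x(s))=O(s^3)$ by Fact~\ref{fact:bochner}. No exponent smaller than $3/4$ is possible.
\end{proof}

\subsection{Instantons and Higgs bundles}

Let $G$ be a compact Lie group, and let $P$ be a principal $G$-bundle over a closed connected oriented Riemannian manifold $X$. We consider two affine spaces on which the gauge group acts.

\emph{Instantons.} Here $X$ is a hyperk\"ahler four-manifold, that is, a K3 surface or a flat torus, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. A point $x=A$ is a connection on $P$. Up to sign, $\mu_i(A)=*(F_A\wedge\omega_i)$. Thus $f(A)=\|F_A^+\|_{L^2}^2$ differs from the Yang--Mills energy $\|F_A\|_{L^2}^2/2$ by a constant.

\emph{Higgs bundles.} Here $X$ is a surface. A point is a pair $x=(A,\phi)$, where $A$ is a connection and $\phi\in\Omega^1(\ad P)$. Up to sign, the components of $\mu$ are $*(F_A-\frac12[\phi\wedge\phi])$, $*d_A\phi$, and $d_A^*\phi$. Its zeros are the solutions of Hitchin's equations.

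We use the following standard facts \cite{dk,hitchin}. In both cases, $\mu$ is a hyperk\"ahler moment map for the $L^2$ metric. Hence \eqref{eq:moment}, \eqref{eq:bracket}, and Fact~\ref{fact:bochner} hold for smooth data. The infinitesimal action $L_x\eta$ is $-d_A\eta$ or $(-d_A\eta,[\eta,\phi])$, so that $L_{x+w}\eta=L_x\eta+[\eta,w]$.

Let $\overline x$ be a smooth zero of $\mu$, and define $L$, $K$, and $V$ by \eqref{eq:KV}, with $K$ the stabilizer in the gauge group. This stabilizer is a compact Lie group with Lie algebra $\fk=\Ker L$. We have $\mu(\overline x+w)=Dw+Q(w)$, where $D$ is a first-order differential operator, $Q$ is pointwise quadratic, and $(L^*,D)$ is elliptic. Finally, by the slice theorem, every smooth $x$ close to $\overline x$ in $W^{2,2}$ is gauge equivalent to $\overline x+w$, where $w$ is smooth, small in $W^{2,2}$, and satisfies $L^*w=0$.

\begin{theorem}\label{thm:gauge}
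There exists $c>0$ such that every smooth $x$ sufficiently close to $\overline x$ in $W^{2,2}$ satisfies
$$\|\nabla f(x)\|_{L^2}\geq c\,f(x)^{3/4}.$$
If $\fk$ acts trivially on $V$, then $3/4$ can be replaced by $1/2$. Otherwise, it cannot be replaced by any smaller exponent.
\end{theorem}
\begin{proof}
Unmarked norms are $L^2$ norms. By gauge invariance, we may take $x=\overline x+w$ with $w$ smooth and $L^*w=0$.

\textit{Step 1: Check the assumptions.} Let $\cX:=\{w\in W^{1,2}:L^*w=0\}$ and $\cE:=L^2(\ad P)^3$. We define the $W^{1,2}$ norm using the connection in $\overline x$, so that it is invariant under $K$. Since $\dim X\leq4$, we have $W^{1,2}\subseteq L^4$. Hence $w\mapsto Dw+Q(w)$ is a continuous quadratic polynomial from $\cX$ to $\cE$.

Ellipticity gives \ref{A1}. As in Step 1 of the proof of Theorem~\ref{thm:manifold}, $DL=0$ and $\Ker D^*=\fk^3$. Thus the range of $D|_{\cX}$ is $(\fk^3)^\perp$. If $z\in\cX$ and $\zeta\in(\fk_z)^3$, then $L\zeta_i+[\zeta_i,z]=0$. Identity \eqref{eq:moment}, extended by continuity, now gives \ref{A2}.

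The norm of the derivative of $f$ on $\cX$ is at most $C\|\nabla f(x)\|$. The claim about the exponent $1/2$ therefore follows from Theorem~\ref{thm:composition}.

\textit{Step 2: Absorb the cubic term.} Let $\xi:=\mu(x)$. The Kato and Sobolev inequalities give $\|\xi_i\|_{L^4}\leq C(\|L_x\xi_i\|+\|\xi_i\|)$, with $C$ independent of $x$. Hence
$$|\langle\xi_3,[\xi_1,\xi_2]\rangle|\leq C\|\xi\|\,\|\xi\|_{L^4}^2\leq C\|\xi\|\sum_i\|L_x\xi_i\|^2+C\|\xi\|^3 .$$
Since $\|\xi\|$ is small, Fact~\ref{fact:bochner} yields
\begin{equation}\label{eq:gaugeB}
\|L_x\xi_i\|\leq C\big(\|\nabla f(x)\|+\|\xi\|^{3/2}\big).
\end{equation}

\textit{Step 3: Apply the symmetry rule.} Write $\xi_i=\kappa_i+\theta_i$, with $\kappa_i\in\fk$ and $\theta_i\perp\fk$. Then
$$L_x\xi_i=[\kappa_i,w]+L\theta_i+[\theta_i,w].$$
The first two terms are orthogonal in $L^2$, because $K$ preserves $\Ker L^*$. The Poincar\'e inequality $\|\theta_i\|_{W^{1,2}}\leq C\|L\theta_i\|$ bounds the third:
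$$\|[\theta_i,w]\|\leq C\|\theta_i\|_{L^4}\|w\|_{L^4}\leq C\|w\|_{W^{1,2}}\|L\theta_i\| .$$
For small $w$, it follows that $\|[\kappa_i,w]\|\leq\|L_x\xi_i\|\cdot C$.

Let $\pi$ be the $L^2$-orthogonal projection onto $V$. It is equivariant, and all norms on $V$ are equivalent. Hence $|\kappa_i\,\pi w|\leq C\|[\kappa_i,w]\|$. Together with \eqref{eq:gaugeB}, this gives \eqref{eq:localB}. Theorem~\ref{thm:local} then yields the exponent $3/4$, as in the proof of Theorem~\ref{thm:manifold}.

\textit{Step 4: Show optimality.} Repeat Step 3 of the proof of Theorem~\ref{thm:manifold} with the curve $x(s):=\overline x+su+s^2w$. The sections $u$ and $w$ are smooth by elliptic regularity, so the expansions used there hold in every $C^k$ norm.
\end{proof}

Fact~\ref{fact:flow} turns this theorem into a rate that does not depend on the singularity of the moduli space.

\begin{corollary}
Let $x(t)$ be a smooth solution of $x'=-\nabla f(x)$ that converges to $\overline x$ in $W^{2,2}$. Then $f(x(t))=O(t^{-2})$ and $\|x(t)-\overline x\|_{L^2}=O(t^{-1/2})$. In particular, this holds for every Yang--Mills flow on a K3 surface or a flat four-torus that converges in $W^{2,2}$ to an instanton.
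\end{corollary}

\appendix
\section{Appendix}

\subsection{Counterexample}

The complex moment map $\mu_\C:=\mu_2+\sqrt{-1}\,\mu_3$ is equivariant and quadratic, and it satisfies \eqref{eq:vanish}. However, the Bochner identity for $|\mu_\C|^2$ involves $\mu_1$, which $|\mu_\C|$ does not control. The next example shows that the inequality itself can fail.

\begin{example}\label{ex}
\normalfont
Let $K=\mathrm{SU}(2)$ act on the space of binary quintics $\sum_{j=0}^5\binom5ja_jy_1^{5-j}y_2^j$, which is isomorphic to $\Hq^3$. By the Clebsch--Gordan formula, $\mu_\C$ is a nonzero multiple of the fourth transvectant. Its coefficients are
$$q_0=a_0a_4-4a_1a_3+3a_2^2,\qquad q_1=a_0a_5-3a_1a_4+2a_2a_3,\qquad q_2=a_1a_5-4a_2a_4+3a_3^2 .$$
Distinct weight spaces are orthogonal. Hence $g:=|\mu_\C|^2/2$ equals $\sum_j\lambda_j|q_j|^2/2$ for some $\lambda_0,\lambda_1,\lambda_2>0$. For small $s>0$, take
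$$a=(1,\,0,\,s,\,0,\,\tau-3s^2,\,0),\qquad\tau:=\frac{48\lambda_2s^4}{\lambda_0+16\lambda_2s^2}.$$
Then $q_0=\tau$, $q_1=0$, and $q_2=12s^3-4s\tau$, so $g(a)$ is of exact order $s^6$. The choice of $\tau$ gives $\lambda_0q_0=4s\lambda_2q_2$. Therefore
$$dg_a=\lambda_2q_2\operatorname{Re}\big(4s\,dq_0+dq_2\big)=\lambda_2q_2\operatorname{Re}\big(4sa_4\,da_0+(24s^2-4a_4)\,da_2\big)=O(s^5).$$
Thus $g$ has no exponent smaller than $5/6$ at the quintic $y_1^5$.

Now fix any $\ell>0$, and multiply $a$ by the factor of order $s^{-3/2}$ that makes $g$ equal to $\ell$. The gradient becomes $O(s^{1/2})$. Consequently, no inequality $|\nabla g|\geq cg^\theta$ holds on a sublevel set $\{g\leq\ell\}$, whatever the value of $\theta$.
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{ah} T.~Amdeberhan and T.~H. H\`a. Optimal \Loj--Simon exponents and the intrinsic singularities of analytic functionals. arXiv:2609.29918, 2026.
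\bibitem{bl} J.-P. Bourguignon and H.~B. Lawson. Stability and isolation phenomena for Yang--Mills fields. \emph{Comm. Math. Phys.}, 79, 1981.
\bibitem{bredon} G.~E. Bredon. \emph{Introduction to Compact Transformation Groups}. Academic Press, 1972.
\bibitem{dk} S.~K. Donaldson and P.~B. Kronheimer. \emph{The Geometry of Four-Manifolds}. Oxford University Press, 1990.
\bibitem{feehan-flat} P.~M.~N. Feehan. Morse theory for the Yang--Mills energy function near flat connections. arXiv:1906.03954, 2019.
\bibitem{feehan-mb} P.~M.~N. Feehan. Optimal \Loj--Simon inequalities and Morse--Bott Yang--Mills energy functions. \emph{Adv. Calc. Var.}, 15, 2022.
\bibitem{fisher} J.~Fisher. Morse theory with the norm-square of a hyperk\"ahler moment map. \emph{Q. J. Math.}, 65, 2014. arXiv:1205.4260.
\bibitem{thesis} J.~Fisher. \emph{The Topology and Geometry of Hyperk\"ahler Quotients}. PhD thesis, University of Toronto. arXiv:1611.01996.
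\bibitem{hitchin} N.~J. Hitchin. The self-duality equations on a Riemann surface. \emph{Proc. London Math. Soc.}, 55, 1987.
\bibitem{hklr} N.~J. Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v{c}ek. Hyperk\"ahler metrics and supersymmetry. \emph{Comm. Math. Phys.}, 108, 1987.
\bibitem{jkk} L.~Jeffrey, Y.-H. Kiem, and F.~Kirwan. On the cohomology of hyperk\"ahler quotients. \emph{Transform. Groups}, 14, 2009.
\bibitem{jo} C.~Josz and W.~Ouyang. Computing Kurdyka--\Loj{} exponents via composition and symmetry. arXiv:2602.22553, 2026.
\bibitem{kirwan} F.~Kirwan. Partial desingularisations of quotients of nonsingular varieties and their Betti numbers. \emph{Ann. of Math.}, 122, 1985.
\bibitem{loj} S.~\Loj. Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels. In \emph{Les \'Equations aux D\'eriv\'ees Partielles}. CNRS, 1963.
\bibitem{nakajima} H.~Nakajima. Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras. \emph{Duke Math. J.}, 76, 1994.
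\bibitem{neeman} A.~Neeman. The topology of quotient varieties. \emph{Ann. of Math.}, 122, 1985.
\bibitem{rade} J.~R\aa{}de. On the Yang--Mills heat equation in two and three dimensions. \emph{J. Reine Angew. Math.}, 431, 1992.
\bibitem{simon} L.~Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.}, 118, 1983.
\bibitem{wilkin} G.~Wilkin. Morse theory for the space of Higgs bundles. \emph{Comm. Anal. Geom.}, 16, 2008.
\bibitem{woodward} C.~T. Woodward. Localization for the norm-square of the moment map and the two-dimensional Yang--Mills integral. \emph{J. Symplectic Geom.}, 3, 2005.
\end{thebibliography}

\end{document}
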